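\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Id}{{\bf 1}}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Periodic Strichartz estimates in $L^7$]
{Periodic Strichartz estimates in $L^7$ for KdV type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the discrete restriction conjecture for the curves $(n,n^d)$,
$d\geq 3$, for all exponents $p\leq 7$, with the usual loss of $N^\e$.
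Bourgain's 1993 estimate for the KdV equation reaches $p=6$. The main step is
an $L^3$ estimate for exponential sums over the chords of the curve, which is
obtained by a sieve.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 3$ be an integer and $\T=\mathbb R/\Z$. This paper is about the
periodic Strichartz inequality
\begin{equation}\label{Stri}
\Big\|\sum_{n=-N}^N a_n e^{2\pi i(nx+n^dt)}\Big\|_{L^p(\T^2)}
\leq K_{d,p,N}\Big(\sum_{n=-N}^N|a_n|^2\Big)^{1/2},
\end{equation}
in which $K_{d,p,N}$ denotes the least admissible constant. For odd $d$ the sum
is, after a rescaling of time, a solution of $\partial_tu+\partial_x^du=0$. Thus
$d=3$ belongs to the KdV equation and $d=5$ to the fifth order KdV type
equations. The discrete restriction conjecture (see \cite{B,HL1,HW}), in its
form with an $\e$-loss, asserts that
\begin{equation}\label{conj}
K_{d,p,N}\leq C_{d,p,\e}N^\e\big(1+N^{\frac12-\frac{d+1}{p}}\big).
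\end{equation}
In particular no power of $N$ should be lost for $p\leq 2(d+1)$. This is known
for $p\leq 6$. Our main result extends the range by a full unit.

\begin{theorem}\label{thm1}
Let $d\geq3$ and $2\leq p\leq 7$. For every $\e>0$ there is a constant $C$,
depending only on $d$ and $\e$, such that
\begin{equation}
K_{d,p,N}\leq CN^\e .
\end{equation}
\end{theorem}

For odd $d$, a dyadic decomposition then shows that the linear solution with
data $\phi$ satisfies $\|u\|_{L^7(\T\times[0,1])}\leq C_{d,s}\|\phi\|_{H^s}$ for
all $s>0$.

Theorem \ref{thm1} is deduced from an estimate for the chords of the curve. Put
$\gamma(n)=(n,n^d)$ and
\begin{equation}
\cC_N=\{\gamma(m)-\gamma(n):\ 1\leq m,n\leq N,\ m\neq n\}.
\end{equation}
A \emph{chord sum} is a trigonometric polynomial on $\T^2$ with spectrum in
$\cC_N$. Its coefficients are arbitrary.

\begin{theorem}\label{thm2}
Let $d\geq3$ and $\e>0$. Every chord sum $H$ satisfies
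\begin{equation}
\|H\|_{L^3(\T^2)}\leq C_{d,\e}N^\e\|H\|_{L^2(\T^2)}.
\end{equation}
\end{theorem}

Theorem \ref{thm1} also improves the bounds at the eighth moment, which is the
critical one for KdV. As in \cite{HL2}, let $S(N;b)$ be the $2b$-th moment of
the sum in (\ref{Stri}) when all $a_n$ equal $1$.

\begin{corollary}\label{cor}
For $d\geq3$ we have $K_{d,8,N}^8\leq C_{d,\e}N^{1/3+\e}$. For $d=3$ we have
$S(N;4)\leq C_\e N^{17/4+\e}$.
\end{corollary}

\begin{remark}
We do not reach the conjectured endpoint. For $d=3$, the estimate (\ref{conj})
remains open in the range $7<p<10$.
\end{remark}

The $L^6$ estimate is due to Bourgain \cite{B} for $d=3$ and to Hu and Li
\cite{HL2} for odd $d$. For general $d$ it follows from the decoupling theorem
of Bourgain and Demeter \cite{BD}. We know of no published estimate with only
an $N^\e$ loss for any $p>6$, even when all $a_n$ equal $1$. Later progress on
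(\ref{conj}) has come from large $p$. Hu and Li proved it for $p\geq14$ when
$d=3$ \cite{HL1}, and for $p$ exponentially large in $d$ in general \cite{HL2}.
Lai and Ding \cite{LD} reached $p\geq d(d+1)$, and Hughes and Wooley \cite{HW}
reached $p\geq10$ for $d=3$. Also for $d=3$, Wooley \cite{Wo} found the sharp
ninth moment with unit coefficients and the bound $S(N;4)\leq CN^{13/3+\e}$.
Maldague \cite{M} recently obtained a sharp ninth moment with mixed
$\ell^2$--$\ell^\infty$ control of the coefficients. Lai and Wu \cite{LW}
lowered the exponent of $N$ in $K_{3,8,N}^8$ from $1/2$ to $1/2-1/47500$.

The passage from Theorem \ref{thm2} to Theorem \ref{thm1} is a single step of
the high-low method of Guth, Maldague and Wang \cite{GMW}, carried out with
residue classes as in \cite{GLY}. Chords whose endpoints are congruent modulo a
prime also play a central role in \cite{LW}.

Theorem \ref{thm2} rests on the fact that, for $d\geq3$, the chords miss a
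positive proportion of the residue classes modulo suitable primes $r$.
Consequently every chord sum is the image of another one under an average of
convolution operators on $r$-torsion points, with kernels of size $O(1/r)$. The
multipliers are the weights of Browning's polynomial sieve \cite{Br}, which
extends Heath-Brown's square sieve \cite{HB}. We show that this average
contracts the large values of a chord sum in $L^p$ for $2<p<3$. The obstacle is
a level set that meets a typical coset of the $r$-torsion in about $r$ points.
We remove it by an inverse theorem for the large sieve on $\T^2$ (Proposition
\ref{propinv}). One step in its proof, Lemma \ref{lemwalsh}, adapts Walsh's
method \cite{Wa} for the inverse sieve problem of Helfgott and Venkatesh
\cite{HV}.

Throughout, $e(s)=e^{2\pi is}$, $L=\log N$, and $N$ is large. Points of $\T^2$
are written $z=(x,t)$ and frequencies $v=(h,y)$. We let
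$G_q=(q^{-1}\Z/\Z)^2\subset\T^2$ be the group of $q$-torsion points. The
notation $A\lesssim B$ means $A\leq CB$, where $C$ may depend on $d$ and on the
fixed parameters $p,\e,\eta$. Finally, $\Lambda_{p,N}\geq1$ is the least
constant such that $\|H\|_p\leq\Lambda_{p,N}\|H\|_2$ for all chord sums $H$.

\section{Two examples}

The first example explains the hypotheses of Theorem \ref{thm2}. If $d=2$, the
chords $\gamma(n+1)-\gamma(n)=(1,2n+1)$ form an arithmetic progression. Summing
over them with unit coefficients gives $\Lambda_{p,N}\gtrsim N^{1/2-1/p}$, so
the theorem fails for the parabola for every $p>2$. The same would happen for
all even $d$ if negative endpoints were allowed, because
$\gamma(n)-\gamma(-n)=(2n,0)$.

The second example limits the exponent. Let $H$ have coefficient $1$ at every
point of $\cC_N$. Then $\|H\|_2\leq N$, while $|H|\gtrsim N^2$ for
$|x|\leq 1/(20N)$ and $|t|\leq1/(20N^d)$. Hence
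$\Lambda_{p,N}\gtrsim N^{1-(d+1)/p}$. For $d=3$ the exponent in Theorem
\ref{thm2} therefore cannot exceed $4$. By Proposition \ref{propred} below, the
exponent $4$ would imply the whole of (\ref{conj}) for $d=3$.

\section{Proof of Theorem \ref{thm1}}

Each point of $\cC_N$ comes from exactly one pair $(m,n)$, since
$(n+h)^d-n^d$ is strictly monotone in $n$ when $h\neq0$ and $n,n+h>0$. Theorem
\ref{thm1} follows from Theorem \ref{thm2}, H\"older's inequality, and the case
$p=3$ of the next result.

\begin{proposition}\label{propred}
For $p\geq2$ we have $K_{d,p+4,N}^{p+4}\lesssim L^{p+1}\Lambda_{p,N}^p$.
\end{proposition}

\begin{proof}
By the triangle inequality and the substitution $(x,t)\mapsto(-x,(-1)^dt)$, it
suffices to treat
\[
f(z)=\sum_{n=1}^Na_ne(\gamma(n)\cdot z),\qquad\sum_n|a_n|^2=1 .
\]
Let $E_\lambda=\{|f|>\lambda\}$, where $\lambda_0\leq\lambda\leq N^{1/2}$ and
$\lambda_0$ is large in terms of $d$. For a prime
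$q\in(\lambda^2/4,\lambda^2/2]$ and $\xi\in\F_q$, let $f_\xi$ be the part of $f$
with $n\equiv\xi\pmod q$. Then
\[
g:=\sum_\xi|f_\xi|^2=1+H,
\]
where $H$ is a real chord sum with
\[
\|H\|_2^2=\sum_{m\neq n,\ q\mid m-n}|a_m|^2|a_n|^2 .
\]
There are $\gtrsim\lambda^2/L$ choices of $q$, and each $m-n$ has $O(L)$ prime
divisors. We may thus fix $q$ with $\|H\|_2\lesssim L/\lambda$.

For $\rho\in G_q$ we have $f(z+\rho)=\sum_\xi f_\xi(z)e(\gamma(\xi)\cdot\rho)$.
In particular $g$ is $G_q$-invariant. A nonzero $w\in\F_q^2$ has at most $d-1$
representations as $\gamma(\xi)-\gamma(\xi')$, because $q>d$. Orthogonality and
the Cauchy--Schwarz inequality give
\[
\frac1{q^2}\sum_{\rho\in G_q}|f(z+\rho)|^4
=\sum_{w\in\F_q^2}\Big|\sum_{\gamma(\xi)-\gamma(\xi')=w}
f_\xi(z)\overline{f_{\xi'}(z)}\Big|^2\leq d\,g(z)^2 .
\]
Since $|f|^2\leq qg$, the set $E_\lambda$ lies in the $G_q$-invariant set
$U=\{g\geq2\}$. On $U$ we have $H\geq1$ and $g\leq2H$. Therefore
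\[
\lambda^4|E_\lambda|\leq\int_U|f|^4\leq d\int_Ug^2\leq4d\int|H|^p
\lesssim\Lambda_{p,N}^pL^p\lambda^{-p}.
\]
As $|f|\leq N^{1/2}$, integration against $\lambda^{p+3}\,d\lambda$ finishes
the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Hughes and Wooley \cite[Theorems 1.2 and 3.4]{HW} proved that
$K_{d,10,N}^{10}\lesssim N^{1+\e}$ for $d\geq3$. The first claim follows from
this, Theorem \ref{thm1}, and
$\int|f|^8\leq(\int|f|^7)^{2/3}(\int|f|^{10})^{1/3}$. For $d=3$ and unit
coefficients, the seventh moment is $O(N^{7/2+\e})$ by Theorem \ref{thm1}, and
the ninth is $O(N^{5+\e})$ by \cite[Theorem 1.1]{Wo}. The second claim follows
by the Cauchy--Schwarz inequality.
\end{proof}

\section{Estimates along closed geodesics}

For a primitive vector $w=(w_1,w_2)\in\Z^2$, set
\[
A^wF(z)=\int_0^1F\big(z+s(w_2,-w_1)\big)\,ds .
\]
This is the average of $F$ over a closed geodesic through $z$. It is also the
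Fourier projection onto $\Z w$.

\begin{lemma}\label{lemgeo}
Let $H$ be a chord sum with $\|H\|_2=1$, and let $\e>0$. Then
\begin{equation}\label{geo1}
\|A^w|H|^2\|_\infty\lesssim N^\e
\end{equation}
uniformly for primitive $w\neq\pm(0,1)$, and
\begin{equation}\label{geo2}
\|A^{(0,1)}|H|^2\|_2\lesssim N^\e .
\end{equation}
\end{lemma}

\begin{proof}
We have $A^w|H|^2=\sum_\ell|H_\ell|^2$. Here $\ell$ runs over the lines
parallel to $w$, and $H_\ell$ is the part of $H$ with spectrum in $\ell$.

For (\ref{geo1}) it suffices to show that a line $\beta y=\alpha h+c$ with
$\beta\neq0$ contains $O(N^\e)$ points of $\cC_N$. If it contains two, we may
take $\alpha,\beta,c$ to be integers of size $N^{O(1)}$. Every
$(h,y)\in\cC_N$ has $h\mid y$, so the points on the line have $h\mid c$. If
$c\neq0$, the divisor bound applies. If $c=0$, then $(m^d-n^d)/(m-n)$ equals a
fixed positive integer $u\leq dN^{d-1}$. Let $\zeta=e(1/d)$, which is not real.
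The number $m-\zeta n$ determines $(m,n)$, divides $u$ in $\Z[\zeta]$, and has
all its conjugates bounded by $2N$. The ideal $(u)$ has $O(N^\e)$ divisors. Two
such numbers generating the same ideal differ by a unit whose conjugates are
bounded by $N^{O(1)}$. By Dirichlet's unit theorem there are $L^{O(1)}$ such
units. This proves (\ref{geo1}).

For (\ref{geo2}), each line $\ell$ has a fixed first coordinate $h\neq0$. The
second coordinates of its chords are values of $P_h(n)=(n+h)^d-n^d$. If
$P_h(n)-P_h(n')=u\neq0$, then $n-n'$ divides $u$. Once $n-n'$ is fixed, $n'$
solves an equation of degree $d-2\geq1$. So there are $O(N^\e)$ solutions, and
hence $\|H_\ell\|_4^2\lesssim N^\e\|H_\ell\|_2^2$. Summing over $\ell$ gives
(\ref{geo2}).
\end{proof}

\section{Proof of Theorem \ref{thm2}}

From now on we fix $2<p<3$ and $0<\eta<1/2$, and put $R=N^\eta$. We shall prove
\begin{equation}\label{goal}
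\Lambda_{p,N}\lesssim R^4 .
\end{equation}
This suffices. Indeed, a chord sum has $\|H\|_\infty\leq N\|H\|_2$, so
$\Lambda_{3,N}^3\leq N^{3-p}\Lambda_{p,N}^p$. One then takes $p$ close to $3$
and $\eta$ close to $0$.

Let $\cP$ be the set of primes $r\in(R,2R]$ with $r\equiv1\pmod{d-1}$, so that
$R/L\lesssim\#\cP\lesssim R$. We write $\E_r$ for the average over $r\in\cP$.
A nonzero integer of size at most $N^j$ has at most $j/\eta$ prime divisors in
$\cP$. This fact will be used repeatedly.

The first of our two main propositions supplies the sieve weights. It is proved
in Section \ref{secsieve}.

\begin{proposition}\label{propsieve}
For each $r\in\cP$ there is a function $\psi_r:\F_r^2\to[-C_d,C_d]$ with the
following properties. It vanishes when $h\equiv0$. It is at least $1/2$ at
every $v=(h,y)\in\cC_N$ with $r\nmid h$. Moreover
\begin{equation}\label{kernel}
\Big|\sum_{v\in\F_r^2}\psi_r(v)e(v\cdot\rho)\Big|\leq C_d\,r
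\qquad\text{for all }\rho\in G_r .
\end{equation}
\end{proposition}

Let $T_r$ be the Fourier multiplier on $\T^2$ with symbol $\psi_r(v\bmod r)$.
By (\ref{kernel}),
\begin{equation}\label{Tr}
T_rF(z)=\sum_{\rho\in G_r}\kappa_r(\rho)F(z+\rho),\qquad
|\kappa_r(\rho)|\lesssim1/r .
\end{equation}
Thus $T_r$ acts separately on each coset of $G_r$. Its $\ell^2$ norm there is
$O(1)$, because its eigenvalues are the values of $\psi_r$.

Divide $\T^2$ into half-open squares of side $\Delta=N^{-d-2}$, called
\emph{cells}. A \emph{cell set} is a nonempty union of cells. For a cell set
$B$, let $B^+$ consist of the cells of $B$ and the eight neighbors of each.
For any measurable $B$ define
\[
n_q^B(z)=\#\big(B\cap(z+G_q)\big),\qquad
\Theta(B)=\E_r\int_B\min\{n_r^B(z)/R,\,1\}\,dz .
\]
The quantity $\Theta(B)$ increases with $B$ and is at most $|B|$.

\begin{definition}
A cell set $B$ is \emph{sparse} if $A^w\Id_B\leq R^{-2}$ everywhere, for every
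primitive $w$.
\end{definition}

A sparse set has $|B|\leq R^{-2}$. A thin strip around a closed geodesic has
$\Theta(B)\gtrsim|B|$. The second proposition says that sparse sets behave
better by a power of $R$. It is proved in Section \ref{secinv}.

\begin{proposition}\label{propinv}
There is $\delta=\delta(d,\eta)>0$ such that $\Theta(B)\leq R^{-\delta}|B|$ for
every cell set $B$ with $B^+$ sparse.
\end{proposition}

To a cell set $B$ we attach the probability measure
$\nu_B(v)=|\wh{\Id_B}(v)|^2/|B|$ on $\Z^2$, and the quantity
\[
M(B)=L|B|+R|B|^2 .
\]
By Parseval's identity,
\begin{equation}\label{pars}
\int_Bn_q^B=\sum_{\rho\in G_q}|B\cap(B-\rho)|=q^2|B|\,\nu_B(q\Z^2).
\end{equation}
We need the following form of the large sieve.

\begin{lemma}\label{lemls}
Every cell set $B$ satisfies
\begin{gather}
\nu_B\{|v|_\infty>N^{d+3}\}\lesssim1/N,\label{tail}\\
\E_r\int_Bn_r^B\lesssim R\,M(B),\label{ls1}\\
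\E_r\E_s\,\Id_{r\neq s}\int_Bn_{rs}^B\lesssim L^2R^2|B|+R^4|B|^2.\label{ls2}
\end{gather}
\end{lemma}

\begin{proof}
For $|\zeta|_\infty\leq\Delta/N$, arguing cell by cell gives
$\|\Id_B-\Id_B(\cdot+\zeta)\|_2^2\lesssim|B|/N$. The average of
$|1-e(v\cdot\zeta)|^2$ over these $\zeta$ is $\gtrsim1$ when
$|v|_\infty>N/\Delta$. This proves (\ref{tail}). Next, $\nu_B(0)=|B|$, and a
nonzero $v$ with $|v|_\infty\leq N^{d+3}$ is divisible by $O(1)$ primes of
$\cP$. Since $R^2\leq N$, we obtain
\[
\E_r\,\nu_B(r\Z^2)\lesssim|B|+L/R,\qquad
\E_r\E_s\,\Id_{r\neq s}\,\nu_B(rs\Z^2)\lesssim|B|+L^2/R^2 .
\]
Now apply (\ref{pars}).
\end{proof}

\begin{lemma}\label{lembil}
Let $B$ and $E$ be cell sets, and suppose $|F|\leq\Id_B$ and $|F'|\leq\Id_E$.
Then
\[
\E_r|\langle T_rF,F'\rangle|\lesssim
\Big(\frac{\Theta(E)}{|E|}\Big)^{\frac3p-1}M(B)^{\frac1p}|E|^{1-\frac1p}.
\]
\end{lemma}

\begin{proof}
Put $a=n_r^B/r$ and $b=n_r^E/r$. On a coset of $G_r$, the sum of
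$T_rF\cdot\overline{F'}$ is $O(rab)$ by (\ref{Tr}). It is also $O(r\sqrt{ab})$
by the $\ell^2$ bound. So the left side is at most a constant times
\[
J=\E_r\int_{\T^2}\frac1r\min\{ab,\sqrt{ab}\}.
\]
The functions $a$ and $b$ are $G_r$-invariant. Hence
\begin{gather*}
\int\frac ar=|B|,\qquad\int\frac br=|E|,\qquad
\E_r\int\frac{a^2}r=\E_r\frac1r\int_Bn_r^B\lesssim M(B),\\
\E_r\int\frac{b\min\{b,1\}}r=\E_r\int_E\min\{b,1\}\leq\Theta(E).
\end{gather*}
The minimum in $J$ is at most $(ab)^{2/3}$. It is also at most
$\big((a+a^2)\,b\min\{b,1\}\big)^{1/2}$, as one sees by treating $b\geq1$ and
$b<1$ separately. H\"older's inequality therefore gives
\[
J\lesssim M(B)^{1/3}|E|^{2/3}\qquad\text{and}\qquad
J\lesssim M(B)^{1/2}\Theta(E)^{1/2}.
\]
Take the geometric mean of these bounds with weights $3-6/p$ and $6/p-2$.
\end{proof}

We can now prove (\ref{goal}). Write $\Lambda=\Lambda_{p,N}$.

Let $H$ be any chord sum with $\|H\|_2\leq4$. Then $|H|\leq4N$, and $H$ varies
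by at most $1$ between points at $\ell^\infty$ distance at most $2\Delta$. Let
$B_1(H)$ be the union of the cells on which $\sup|H|\leq2$. For $j\geq2$, let
$B_j(H)$ be the union of those on which $2^{j-1}<\sup|H|\leq2^j$. Only $O(L)$
of these sets are nonempty. For $j\geq2$ we have $|H|\geq2^{j-2}$ on
$B_j(H)^+$. Hence, for all $j\geq1$,
\begin{equation}\label{Bj}
|B_j(H)|\lesssim\min\{2^{-2j},\,2^{-jp}\Lambda^p\},\qquad
2^{jp}M(B_j(H))\lesssim L\Lambda^p+R .
\end{equation}

Now choose $H$ with $\|H\|_2=1$ and $\|H\|_p=\Lambda$. For some $j$, the set
$E_0=B_j(H)$ and the number $\lambda=2^j$ satisfy
\begin{equation}\label{pigeon}
\lambda^p|E_0|\gtrsim\Lambda^p/L .
\end{equation}
If $\lambda\leq R^6$, then (\ref{Bj}) gives
$\Lambda^p\lesssim L\lambda^{p-2}\leq LR^6$, and (\ref{goal}) holds. So assume
$\lambda>R^6$.

We first pass to a large subset $E$ of $E_0$ with $E^+$ sparse. On $E_0^+$ we
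have $|H|\geq\lambda/4$. Apply Lemma \ref{lemgeo} with $\e=\eta/2$. For
$w\neq\pm(0,1)$ it gives
\[
A^w\Id_{E_0^+}\leq16\lambda^{-2}A^w|H|^2\leq R^{-2}.
\]
The set where $A^{(0,1)}\Id_{E_0^+}>R^{-2}$ is a union of horizontal rows of
cells. On it $A^{(0,1)}|H|^2\geq\lambda^2R^{-2}/16$, so its measure is
$O(R^5\lambda^{-4})$ by (\ref{geo2}). Delete these rows and the adjacent ones
from $E_0$, and call the remainder $E$. Since $|E_0|\gtrsim\lambda^{-3}/L$ and
$\lambda>R^6$, we have $|E|\geq|E_0|/2$. By construction $E^+$ is sparse. Thus
$\Theta(E)\leq R^{-\delta}|E|$ by Proposition \ref{propinv}.

For $v=(h,y)\in\cC_N$, only $O(1)$ primes of $\cP$ divide $h$. Proposition
\ref{propsieve} therefore gives $\E_r\psi_r(v)\geq1/4$. Dividing the
coefficients of $H$ by these numbers, we find a chord sum $H'$ with
\[
H=\E_rT_rH',\qquad\|H'\|_2\leq4 .
\]
Write $H'=\sum_i2^iF_i$ with $|F_i|\leq\Id_{B_i(H')}$, and let
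$F'=\Id_EH/|H|$. Lemma \ref{lembil} and (\ref{Bj}), applied to $H'$, yield
\[
\frac\lambda4|E|\leq\langle H,F'\rangle
\leq\sum_i2^i\,\E_r|\langle T_rF_i,F'\rangle|
\lesssim L\,R^{-\delta(\frac3p-1)}(L\Lambda^p+R)^{\frac1p}|E|^{1-\frac1p}.
\]
Together with (\ref{pigeon}), this gives
\[
\Lambda\lesssim L^2R^{-\delta(\frac3p-1)}(\Lambda+R).
\]
Since $p<3$, the factor in front of $\Lambda+R$ tends to $0$ as $N\to\infty$.
Hence $\Lambda\leq R$ for large $N$. This proves (\ref{goal}), and with it
Theorem \ref{thm2}.

\section{Proof of Proposition \ref{propsieve}}\label{secsieve}

In this section the implied constants depend only on $d$. We use two theorems
of Weil. An absolutely irreducible curve of bounded degree over $\F_Q$ has
$Q+O(Q^{1/2})$ points, and a one-variable exponential sum modulo $r$ with a
polynomial phase of degree $d<r$ is $O(r^{1/2})$. We also use the following
consequence of Deligne's work. It is a special case of Hooley's method of
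moments \cite{Ho}, in the form given in \cite[Lemma 3.5]{Br}.

\begin{lemma}\label{lemhoo}
Let $\Phi$ and $\Psi$ be integer polynomials in three variables, of bounded
degree, and let $r$ be a prime. For $Q=r^i$ and $u\in\F_Q$, let $\mathcal N_Q(u)$
be the number of points of $\F_Q^3$ with $\Psi=0$ and $\Phi=u$. Suppose that
for every $i\geq1$ there is a real number $\mathcal N_Q$ with
$\sum_u|\mathcal N_Q(u)-\mathcal N_Q|^2=O(Q^2)$. Then
\[
\sum_{X\in\F_r^3,\ \Psi(X)=0}e(\Phi(X)/r)=O(r).
\]
\end{lemma}

Let $P(X)=(X+1)^d-X^d$, which has degree $d-1$ over $\F_r$. Let $Z$ be the
plane curve $P(X)=P(X')$. The leading form of its equation is
$d(X^{d-1}-X'^{\,d-1})$. Since $r\equiv1\pmod{d-1}$, the closure of $Z$ meets
the line at infinity transversally in $d-1$ distinct smooth $\F_r$-points. At
each of them $X$ has a simple pole. Every geometric component of $Z$ contains
one of these points, and that point lies on no other component. So every
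component is defined over $\F_r$. Their number $c$ is at least $2$, because the
diagonal is a component and $d-1\geq2$. Hence, for large $r$,
\[
\alpha:=\frac{\#Z(\F_r)}r-1=c-1+O(r^{-1/2})\geq\frac12 .
\]

For $w\in\F_r$ let $\mu(w)$ be the number of roots of $P(X)=w$ in $\F_r$. Then
$0\leq\mu\leq d-1$, the mean of $\mu$ is $1$, and the mean of $\mu^2$ is
$\alpha+1$. It follows that
\[
\varphi(w)=\alpha+(\mu(w)-1)(d-1-\mu(w))
\]
is bounded and has mean zero. Define $\psi_r(0,y)=0$, and
$\psi_r(h,y)=\varphi(y/h^d)$ for $h\neq0$. If $(h,y)=\gamma(m)-\gamma(n)$ and
$r\nmid h$, then $y/h^d=P(n/h)$ in $\F_r$. So $\mu(y/h^d)\geq1$, and
$\psi_r(h,y)\geq\alpha\geq1/2$.

It remains to verify (\ref{kernel}). For $\rho=(j/r,k/r)$ the sum in question is
\[
\sum_{h\neq0}\sum_{w\in\F_r}\varphi(w)\,e\big((jh+kh^dw)/r\big).
\]
It vanishes if $k\equiv0$, so let $k\not\equiv0$. The function $\varphi$ is a
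linear combination of $1$, $\mu$ and $\mu^2$ with bounded coefficients. The
constant function contributes $0$. The function $\mu$ contributes
\[
\sum_{m\neq n}e\big((j(m-n)+k(m^d-n^d))/r\big)
=\Big|\sum_{m\in\F_r}e\big((jm+km^d)/r\big)\Big|^2-r=O(r).
\]
The function $\mu^2$ contributes
\[
\sum_{h\in\F_r}\ \sum_{(X,X')\in Z(\F_r)}e\big((jh+kh^dP(X))/r\big)-\#Z(\F_r).
\]
We apply Lemma \ref{lemhoo} with $\Phi=jh+kh^dP(X)$ and $\Psi=P(X)-P(X')$.

Only $O(1)$ points of $Z$ have $P(X)=0$, so $\mathcal N_Q(0)=O(Q)$. If
$u\neq0$, then $h\neq0$, and with $g=1/h$ the equation $\Phi=u$ becomes
\begin{equation}\label{cover}
ug^d-jg^{d-1}=kP(X).
\end{equation}
Let $Z_0$ be a component of $Z$. At a point of $Z_0$ at infinity, $P(X)$ has
valuation $-(d-1)$. Any root $g$ of (\ref{cover}) therefore has valuation
$-(d-1)/d$. Since $d$ and $d-1$ are coprime, (\ref{cover}) is irreducible over
$\overline{\F}_r(Z_0)$. Its leading coefficient is a nonzero constant, so it
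defines an absolutely irreducible curve over $Z_0$, of bounded degree. Only
$O(1)$ points on these $c$ curves have $g=0$ or lie on two of them. Hence
$\mathcal N_Q(u)=cQ+O(Q^{1/2})$ for all $u\neq0$. Lemma \ref{lemhoo} applies
with $\mathcal N_Q=cQ$, and (\ref{kernel}) follows.

\section{Proof of Proposition \ref{propinv}}\label{secinv}

Suppose that $\Theta(B)/|B|$ is large. We shall intersect $B$ with one of its
torsion translates and obtain a much smaller set for which this ratio is still
large. That cannot be repeated often, because a cell set has measure at least
$\Delta^2$. The first two lemmas show that the intersection usually is much
smaller.

\begin{lemma}\label{lemcurve}
Let $B$ be sparse, and let $\Phi$ be a nonzero polynomial in two variables of
degree at most $D$. Then $\nu_B\{\Phi=0\}\leq2D/R$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is irreducible over $\mathbb C$ and of degree $D$. If
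$D=1$, its integer zeros lie in a set $v_0+\Z w$ with $w$ primitive, and
\[
|B|\,\nu_B(v_0+\Z w)=\big\|A^w\big(\Id_B(z)e(-v_0\cdot z)\big)\big\|_2^2
\leq\|A^w\Id_B\|_2^2\leq R^{-2}|B| .
\]
If $D\geq2$, the curve $\Phi=0$ is not invariant under any nonzero translation.
By B\'ezout's theorem, a nonzero vector is a difference of two of its points in
at most $D^2$ ways. Let $W$ be the Fourier projection of $\Id_B$ onto any finite
set of integer points of the curve. Then $\|W\|_4^4\leq(1+D^2)\|W\|_2^4$, and
\[
\|W\|_2^2=\langle W,\Id_B\rangle\leq(1+D^2)^{1/4}\|W\|_2|B|^{3/4}.
\]
Hence $\|W\|_2^2/|B|\leq2D|B|^{1/2}\leq2D/R$.
\end{proof}

\begin{lemma}\label{lemwalsh}
Let $B$ be sparse. There is a set $\cP'\subset\cP$ with
$\#(\cP\setminus\cP')\lesssim R^{4/5}$ such that
\begin{equation}\label{walsh}
\E_r\,\Id_{\cP'}(r)\sum_{\rho\in G_r}|B\cap(B-\rho)|^2\lesssim LR^{4/5}|B|^2 .
\end{equation}
\end{lemma}

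\begin{proof}
Let $\nu$ be $\nu_B$ conditioned on the box $|v|_\infty\leq N^{d+3}$. By
(\ref{tail}) we have $\nu\leq2\nu_B$, so every atom of $\nu$ is at most
$2|B|\leq2R^{-2}$. Let $c_r$ be the probability that two independent samples
from $\nu$ are congruent modulo $r$. Since
$|B\cap(B-\rho)|=|B|\sum_v\nu_B(v)e(v\cdot\rho)$, orthogonality and
(\ref{tail}) give
\begin{equation}\label{coll}
\sum_{\rho\in G_r}|B\cap(B-\rho)|^2=r^2|B|^2\big(c_r+O(1/N)\big).
\end{equation}
Two distinct points of the box are congruent modulo $O(1)$ primes of $\cP$.
Hence $\sum_{r\in\cP}c_r\lesssim1$. Put $D=\lfloor R^{1/5}\rfloor$ and $k=D^2$,
and let $\cP'=\{r\in\cP:c_r\leq k^{-2}\}$. This omits $O(R^{4/5})$ primes. For
$r\in\cP'$, every residue class modulo $r$ has $\nu$-measure at most $1/k$.

Take independent samples $v,v_1,\dots,v_k$ from $\nu$. Let $I$ be the number of
$r\in\cP'$ such that $v\equiv v_i\pmod r$ for some $i$. Since
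$1-(1-\sigma)^k\geq k\sigma/2$ for $0\leq\sigma\leq1/k$, the expectation of $I$
is at least $\frac k2\sum_{r\in\cP'}c_r$.

On the other hand, there are at least $2k$ monomials in two variables of degree
at most $2D$. By Siegel's lemma there is a nonzero integer polynomial $\Phi$ of
degree at most $2D$, with coefficients of size $N^{O(D)}$, which vanishes at
$v_1,\dots,v_k$. We choose it as a function of these $k$ points only. Each
prime counted by $I$ divides $\Phi(v)$, and $|\Phi(v)|\leq N^{O(D)}$. So
$I\lesssim D$ unless $\Phi(v)=0$. The latter event has probability $O(D/R)$ by
Lemma \ref{lemcurve}, and $I\lesssim R$ always. The expectation of $I$ is
therefore $O(D)$, and
\[
\sum_{r\in\cP'}c_r\lesssim D/k\lesssim R^{-1/5}.
\]
Inserting this into (\ref{coll}) and using $\#\cP\gtrsim R/L$, we obtain
(\ref{walsh}).
\end{proof}

\begin{lemma}\label{lemstep}
Fix $\delta>0$, let $N$ be large in terms of $d,\eta,\delta$, and let
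$R^{-1/250}\leq\tau\leq R^{-\delta}$. Suppose that $B$ is a cell set with $B^+$
sparse and $\Theta(B)\geq\tau|B|$. Then there is a cell set $B'\subset B$ with
\[
|B'|\leq R^{-1/10}|B|\qquad\text{and}\qquad\Theta(B')\geq\tau^{24}|B'| .
\]
\end{lemma}

\begin{proof}
Let $\cP'$ be given by Lemma \ref{lemwalsh} for the set $B^+$. For $r\in\cP'$
put
\[
U_r=\{z\in B:\ n_r^B(z)\geq\tau R/4\},
\]
and put $U_r=\emptyset$ for the other $r$. The points with $n_r^B<\tau R/4$
contribute at most $\tau|B|/4$ to $\Theta(B)$, and so do the primes outside
$\cP'$. Hence $\E_r|U_r|\geq\tau|B|/2$. By the Cauchy--Schwarz inequality,
$\E_r\E_s|U_r\cap U_s|\geq\tau^2|B|/4$. For $r\neq s$ define
\[
U_{r,s}=\{z\in U_r\cap U_s:\ n_{rs}^B(z)\leq\tau^{-3}R^2\},
\]
and let $U_{r,r}=\emptyset$. The diagonal $r=s$ costs $O(L|B|/R)$. By
(\ref{ls2}) and $|B|\leq R^{-2}$, the bound on $n_{rs}^B$ costs
$O(\tau^3L^2|B|)$. Since $\tau L^2\to0$, we are left with
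\begin{equation}\label{Urs}
\E_r\E_s|U_{r,s}|\geq\tau^3|B| .
\end{equation}

Call $(z,\rho,\rho')\in\T^2\times G_r\times G_s$ a \emph{rectangle} if all of
$z$, $z+\rho$, $z+\rho'$ and $z+\rho+\rho'$ lie in $U_{r,s}$. Let $Y_{r,s}$ be
the measure of the set of rectangles, with counting measure on
$G_r\times G_s$. We estimate $\E_r\E_sY_{r,s}$ from both sides.

Consider a coset of $G_{rs}=G_r\oplus G_s$ which contains $n$ points of $B$ and
$m\geq1$ points of $U_{r,s}$. Then $n\leq\tau^{-3}R^2$. Regard each of the $m$
points as an edge joining its $G_r$-coset to its $G_s$-coset. Each of these
smaller cosets contains at least $\tau R/4$ points of $B$. So the resulting
bipartite graph has at most
\begin{equation}\label{V}
V=\frac{4n}{\tau R}\leq4\tau^{-4}R
\end{equation}
vertices on each side. By two applications of the Cauchy--Schwarz inequality,
the number of rectangles with $z$ in the given coset is at least
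\[
\frac{m^4}{V^4}=\Big(\frac mn\Big)^4\Big(\frac{\tau R}4\Big)^4
\geq4^{-4}\tau^7R^2\,\frac{m^4}{n^3}.
\]
As functions of the coset, $m/(rs)^2$ and $n/(rs)^2$ have integrals
$|U_{r,s}|$ and $|B|$ over $\T^2$. H\"older's inequality and (\ref{Urs})
therefore give
\begin{equation}\label{lower}
\E_r\E_sY_{r,s}\gtrsim\tau^7R^2\,\frac{(\E_r\E_s|U_{r,s}|)^4}{|B|^3}
\geq\tau^{19}R^2|B| .
\end{equation}

For the upper bound, let $B_\rho$ be the union of the cells of $B$ that meet
$B-\rho$. Then
\begin{equation}\label{Brho}
B\cap(B-\rho)\subset B_\rho\subset B^+\cap(B^+-\rho).
\end{equation}
Fix $z$ and $\rho$. If $(z,\rho,\rho')$ is a rectangle, then $r\in\cP'$, and
both $z$ and $z+\rho'$ lie in $B_\rho$. So there are at most
$n_s^{B_\rho}(z)$ choices of $\rho'$. Different choices place $z+\rho'$ in
different $G_r$-cosets, which are vertices of the graph above. So by (\ref{V})
there are also at most $4\tau^{-4}R$ choices. The number of choices is thus at
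most $4\tau^{-4}R\,\Id_{B_\rho}(z)\min\{n_s^{B_\rho}(z)/R,1\}$. Comparing with
(\ref{lower}), we find
\begin{equation}\label{many}
\E_r\,\Id_{\cP'}(r)\sum_{\rho\in G_r}\Theta(B_\rho)\gtrsim\tau^{23}R|B| .
\end{equation}

Suppose that no nonempty $B_\rho$ can serve as $B'$. Then each $\rho$ has
either $\Theta(B_\rho)\leq\tau^{24}|B_\rho|$ or $|B_\rho|>R^{-1/10}|B|$. In
both cases
\[
\Theta(B_\rho)\leq\tau^{24}|B_\rho|+R^{1/10}|B_\rho|^2/|B| .
\]
We sum this over $\rho$ and average over $r$. Use (\ref{Brho}) and
$|B^+|\leq9|B|$. The first term is estimated by (\ref{pars}) and (\ref{ls1})
for $B^+$, and the second by (\ref{walsh}). With (\ref{many}) this gives
\[
\tau^{23}R|B|\lesssim L\tau^{24}R|B|+LR^{9/10}|B| .
\]
This is false for large $N$, because $L\tau\to0$ and
$\tau^{23}\geq R^{-23/250}$.
\end{proof}

To finish the proof of Proposition \ref{propinv}, fix an integer
$k>10(2d+4)/\eta$ and put $\delta=24^{-k}/250$. Suppose that $B^+$ is sparse
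and $\Theta(B)>R^{-\delta}|B|$. If $B'\subset B$ is a cell set, then
$(B')^+\subset B^+$ is also sparse. We may therefore apply Lemma \ref{lemstep}
successively with $\tau=R^{-24^i\delta}$ for $i=0,\dots,k-1$. The result is a
cell set of measure at most
\[
R^{-k/10}<N^{-2d-4}=\Delta^2 .
\]
This is impossible, since a cell set contains at least one cell. Proposition
\ref{propinv} is proved.

\end{document}
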